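# Universal quadratic forms over totally real fields of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound for the rank of a universal quadratic lattice over an arbitrary totally real field. It tends to infinity whenever the degree and the root discriminant do. For diagonal universal forms and for universality criterion sets, we prove a lower bound that is a power of the degree alone. We also show that only finitely many totally real fields, of all degrees together, admit a universal diagonal form in seven variables. The number seven is optimal.

## 1. Introduction

Let $K$ be a totally real field of degree $d$, with ring of integers $\mathcal O$, unit group $U$, discriminant $\Delta$ and root discriminant $\delta=\Delta^{1/d}$. A superscript $+$ denotes totally positive elements.

A *quadratic lattice* is a finitely generated torsion-free $\mathcal O$-module $L$ with a totally positive definite quadratic map $Q:L\to\mathcal O$. It need not be free or classical. It is *universal* if $Q(L)\supset\mathcal O^+$. Let $m_K$ be the least rank of a universal lattice, and $m_K^{\rm diag}$ the least rank of a universal diagonal form.

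Kala, Krásenský and Romeo [KKR] showed that $K$ has a unique minimal criterion set $\mathcal C_K$, the analogue of the set in the 290-theorem, and that
$$m_K\le m_K^{\rm diag}\le\#\mathcal C_K .$$
They asked how $\#\mathcal C_K$ grows. They suspected that very small criterion sets occur for only finitely many fields, with no restriction on the degree [KKR, §§6.1, 6.4].

### Previous results

* Kala, Kominers, Oller and Yatsyna [KKOY] recently proved Kitaoka's conjecture: only three fields admit a universal *classical ternary* form. The non-classical analogue is open.
* In each fixed degree, only finitely many fields have $m_K=3$ (Kala–Yatsyna [KY]).
* Only finitely many *quadratic* fields have $m_K\le7$ (Kim–Kim–Park [KKP]), while infinitely many have $m_K^{\rm diag}\le 8$ (B. M. Kim [Ki]). Whether "ternary" can be replaced by "septenary" in Kitaoka's conjecture is asked in [Kr].
* The rank $m_K$ is unbounded in degree two [BK] and in every higher degree [Un]. It is large for most quadratic fields [KYZ], most multiquadratic fields of given degree [Ma], and most cubic fields [Ol].

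The results in the last item concern special families, or most fields of a fixed degree. To our knowledge, no lower bound tending to infinity was known for all fields of large degree, even for $\#\mathcal C_K$.

### New results

**Theorem A.** *There is an absolute constant $C$ such that, if $K$ admits a universal lattice of rank $r$, then*
$$d\le Cr^3\log r\qquad\text{or}\qquad\log\delta\le Cr^3 .$$
*If moreover $K$ has units of all signatures, then $\log\delta\le Cr^4\log r$.*

**Theorem B.** *There is an absolute constant $c>0$ such that every totally real field satisfies*
$$\#\mathcal C_K\ \ge\ m_K^{\rm diag}\ \ge\ c\,d^{1/15}.$$

**Theorem C.** *Let $d\ge3$. Only finitely many totally real fields of degree $d$ have $m_K\le8$. Among those with no proper subfield other than $\mathbb Q$, only finitely many have $m_K<3d$.*

**Corollary D.**

1. *Only finitely many totally real fields have $m_K^{\rm diag}\le7$. Hence only finitely many have $\#\mathcal C_K\le7$.*
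2. *For every $r$, only finitely many totally real fields with units of all signatures have $m_K^{\rm diag}\le r$.*
3. *The fields with $m_K\le7$ have bounded root discriminant. Only finitely many of them are abelian.*
4. *Real abelian fields satisfy $m_K\gg(\log d)^{1/3}$.*

*Proof.* For (1), Theorem B bounds the degree, and then Theorem C and [KKP] apply. For (2), Theorems A and B bound $\delta$ and $d$, and Hermite's theorem applies. The first claim of (3) follows from Theorems A and C and [KKP].

Let $K$ be abelian of conductor $f$. For each prime $p\mid f$, the characters of $K$ whose conductor has smaller $p$-part than $f$ form a proper subgroup. The conductor–discriminant formula therefore gives $\delta\ge\sqrt f\ge\sqrt d$. This gives the rest of (3) and, with Theorem A, also (4). ∎

By [Ki], the first statement of (1) fails with $8$ in place of $7$.

One case is not settled here. For non-diagonal lattices, we do not prove that $m_K\to\infty$ in families of bounded root discriminant, such as class field towers. Part (3) reduces the non-classical Kitaoka conjecture, and its septenary version, to such families.

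### Method

Totally positive integers should appear in boxes of volume about $\sqrt\Delta$, whereas the values of a typical lattice should appear only at volume about $\Delta$. So a universal lattice needs an abnormally dense subgroup for every shape of box.

In §3 we show that universality prevents $\mathcal O$ itself from having such subgroups. This uses trace forms, as in [Ya], but we allow them to be slightly indefinite. In §4 we average over all shapes, and show that the Gram determinants of a dense subgroup of $L$ produce too many small elements of $\mathcal O$.

Section 5 treats diagonal forms when $\delta$ is small, using the determinant method of Bombieri and Pila [BP]. Section 6 studies limits of lattices in fixed degree. Its last step is modelled on the isolation argument of Cassels and Swinnerton-Dyer [CS].

The constants $C_i$ and all implied constants are absolute.

## 2. Euclidean lattices

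For a Euclidean lattice $\Lambda$ of rank $n$, put
$$\vartheta(\Lambda)=\log\sum_{v\in\Lambda}e^{-\pi\|v\|^2},\qquad h(\Lambda)=\max_{\Lambda'\subset\Lambda}\bigl(-\log\operatorname{covol}\Lambda'\bigr).$$
Here $\Lambda'$ runs over all subgroups, covolumes are taken in the real span, and $\operatorname{covol}\{0\}=1$. We use three standard facts.

**(E1)** Poisson summation gives $\vartheta(\Lambda)=\vartheta(\Lambda^*)-\log\operatorname{covol}\Lambda$. Hence $\vartheta(\Lambda)\ge h(\Lambda)$, and $\vartheta(t\Lambda)\le\vartheta(\Lambda)+n\log^+(1/t)$ for $t>0$.

**(E2)** The sum of $e^{-\pi\|v\|^2}$ over any translate of $\Lambda$ is at most $e^{\vartheta(\Lambda)}$ [Ba]. Hence $\vartheta(\Lambda)\le\vartheta(\Lambda')+\vartheta(\Lambda/\Lambda')$ for primitive $\Lambda'$.

A *Gaussian vector* is a random $v\in\Lambda$, chosen with probability proportional to $e^{-\pi\|v\|^2}$. The same bound gives $\mathbb E\,e^{2\pi\langle v,y\rangle}\le e^{\pi\|y\|^2}$, and so $\mathbb E\langle v,y\rangle^2\le\|y\|^2/2\pi$.

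**(E3)** If all nonzero vectors have length at least $s$, then $\operatorname{covol}\Lambda\ge(s/\sqrt n)^n$ (Minkowski).

We also need one deep result. A lattice is *stable* if it has covolume $1$ and $h=0$. Regev and Stephens-Davidowitz [RS, Theorem 6.7] showed that Bourgain's slicing conjecture implies that *every stable lattice of rank $n$ has covering radius $O(\sqrt n)$*. Klartag and Lehec [KL] proved the slicing conjecture, so this bound is unconditional.

**Lemma 2.1.** $\vartheta(\Lambda)\le h(\Lambda)+C_1n$.

*Proof.* Suppose first that $\Lambda$ is stable. For $y$ in its Voronoi cell, $e^{-\pi\|v\|^2}\le e^{O(n)}e^{-\pi\|v+y\|^2/2}$. Integrating over the cell and summing over $v$ gives $\vartheta(\Lambda)\le C_1n$.

In general, the canonical filtration [Gr] has successive quotients $t_i\Lambda_i$, with $\Lambda_i$ stable of rank $n_i$ and $t_1<t_2<\cdots$. By (E1) and (E2),
$$\vartheta(\Lambda)\le C_1n+\sum n_i\log^+(1/t_i).$$
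The last sum is $-\log\operatorname{covol}$ of a member of the filtration, so it is at most $h(\Lambda)$. ∎

Index the coordinates of $\mathbb R^d$ by the real embeddings $\sigma$ of $K$, and write $\deg c=\sum c_\sigma$. Let $\mathfrak d^{-1}$ be the codifferent, and put
$$g=\tfrac12\log\Delta=\tfrac d2\log\delta,\qquad \nu=\min_{0\ne\xi\in\mathfrak d^{-1}}|N\xi|\ \ge\ \Delta^{-1}.$$
Let $\mathcal O_c$ denote $\mathcal O$ with squared norm $\sum e^{-2c_\sigma}\sigma(x)^2$. Its covolume is $e^{g-\deg c}$.

**Lemma 2.2.** *There is $C_0\ge1$ such that:*

(a) *If $t\in\mathbb R_{>0}^d$ and $\nu\prod t_\sigma\ge C_0^d$, then at least $4^{-d}e^{-g}\prod t_\sigma$ elements $\alpha\in\mathcal O$ satisfy $0<\sigma(\alpha)<t_\sigma$ for all $\sigma$.*

(b) *If $\deg c\ge-\log\nu$, then $\vartheta(\mathcal O_c)\le\deg c-g+O(d)$.*

*Proof.* Let $\Gamma\subset\mathbb R^d$ be a lattice whose nonzero points satisfy $\prod|y_\sigma|\ge1$. The open unit cubes centred at its points are disjoint. Comparison with an integral gives
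$$\sum_{y\in\Gamma}\prod_\sigma(1+|y_\sigma|)^{-2}\le5^d.\tag{2.1}$$
In particular $\vartheta(\Gamma)=O(d)$. Taking $\Gamma=\mathcal O_c^*$ and using (E1) proves (b).

For (a), fix a smooth $\phi:\mathbb R\to[0,1]$ supported in $(0,1)$, with integral $1/2$. Choose $C_0\geq 1$ so that $|\hat\phi(y)|\le\frac{C_0}{20}|y|^{-1}(1+|y|)^{-2}$. Poisson summation gives
$$\sum_{\alpha\in\mathcal O}\prod_\sigma\phi(\sigma(\alpha)/t_\sigma)=e^{-g}\prod_\sigma t_\sigma\sum_{\xi\in\mathfrak d^{-1}}\prod_\sigma\hat\phi(t_\sigma\sigma(\xi)).$$
In the last sum, $\xi=0$ contributes $2^{-d}$. By (2.1), the other terms contribute at most $4^{-d}$ in absolute value. ∎

## 3. What universality says about $\mathcal O$

In §§3–4, $L$ is a universal lattice of rank $r$; clearly $r\ge2$. Put
$$b(v,w)=Q(v+w)-Q(v)-Q(w)\in\mathcal O.$$
For $a\in\mathbb R^d$, let $L_a$ be the Euclidean lattice $L$, of rank $rd$, with
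$$\|v\|_a^2=\sum_\sigma e^{-2a_\sigma}\sigma(b(v,v)).$$
Write $|U^+/U^2|=2^k$.

**Lemma 3.1.** *We have $2^k\le r$. Every $\xi\in K^\times$ has a unit multiple with at most $k$ negative conjugates.*

*Proof.* If $Q(v)$ is a unit, the reflection $x\mapsto x-b(x,v)Q(v)^{-1}v$ preserves $L$. These reflections generate a finite group. Through any real embedding, it is a real reflection group of rank at most $r$. Every reflection in it is conjugate to a simple one, so there are at most $r$ conjugacy classes of reflections.

If the reflections in $v$ and $w$ are conjugate, then $Q(v)/Q(w)$ is a square. Since $L$ represents all of $U^+$, we get $2^k\le r$.

The signatures of units form a subspace of codimension $k$ in $\mathbb F_2^d$. Some $k$ standard basis vectors span a complement to it, which proves the second claim. ∎

**Proposition 3.2.** *Assume $rk\le d$, and put $R=rd+rk\log\delta$. Then:*

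(a) $\vartheta(\mathcal O_c)\le C_2R$ *whenever* $\deg c\le g$;

(b) $h(L_a)\ge2\deg a-g-C_2R$ *for every* $a$.

*Proof.* Apply Lemma 2.2(a) with $t_\sigma=e^{2a_\sigma}$. Each element counted there equals $Q(v)$ for some $v$ with $\|v\|_a^2\le2d$. Hence
$$\vartheta(L_a)\ge2\deg a-g-8d\qquad\text{if }\ 2\deg a\ge d\log C_0-\log\nu.\tag{3.1}$$

Choose $\xi\in\mathfrak d^{-1}$ with $|N\xi|=\nu$ and at most $k$ negative conjugates. Define $a^0$ by $e^{-2a^0_\sigma}=|\sigma(\xi)|$. The form $\psi=\operatorname{Tr}(\xi b)$ on $L$ is integer-valued and nondegenerate. It has at most $rk$ negative squares, and $|\psi(v,w)|\le\|v\|_{a^0}\|w\|_{a^0}$.

Let $\Lambda'$ be a subgroup of $L_{a^0}$, and let $\Lambda_0$ be the radical of $\psi|_{\Lambda'}$. On $\Lambda'/\Lambda_0$, the form $\psi$ is integral, nondegenerate and dominated by the quotient norm. So $\operatorname{covol}(\Lambda'/\Lambda_0)\ge1$.

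The group $\Lambda_0$ is totally isotropic, so its rank is at most $rk\le d$. By the AM–GM inequality, every nonzero $v\in L$ has $\|v\|_{a^0}^2\ge d\nu^{1/d}\ge d/\delta$. Now (E3) gives $\operatorname{covol}\Lambda_0\ge\delta^{-rk/2}$. Therefore
$$h(L_{a^0})\le\tfrac12rk\log\delta .$$

Put $a=a^0+\frac12(\log C_0)\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. Lemma 2.1 and (E1) give $\vartheta(L_a)=O(R)$. Comparing with (3.1), we obtain
$$-\log\nu\le g+O(R).\tag{3.2}$$

For (a), increase $c$ until $\deg c=\max(g,-\log\nu)$, and apply Lemma 2.2(b) and (3.2).

Part (b) is trivial unless its right side is positive. In that case, if $C_2$ is large enough, (3.2) shows that (3.1) applies. Lemma 2.1 then gives (b). ∎

## 4. Proof of Theorem A

Suppose that $d>Cr^3\log r$ and $\log\delta>Cr^3$, with $C$ large. Put
$$T=\frac g{16r},\qquad\lambda=\frac Tr,\qquad X=2\log\delta=\frac{4g}d.$$
By Lemma 3.1, we have $rk\le d$, and
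$$\frac R\lambda=\frac{32r^3}{\log\delta}+\frac{32r^3k}{d}=O(1/C).\tag{4.1}$$

### 4.1. Densest subspaces

Let $V=L\otimes_{\mathcal O}K$. Write $V\otimes_{\mathbb Q}\mathbb R=\bigoplus V_\sigma$, with projections $\pi_\sigma$. For a $\mathbb Q$-subspace $W\subset V$, define
$$D_a(W)=-\log\operatorname{covol}(L_a\cap W),\qquad p_\sigma(W,a)=\operatorname{tr}(\pi_\sigma P\pi_\sigma),$$
where $P$ is the orthogonal projection onto $W\otimes\mathbb R$ for $\|\cdot\|_a$.

The quantity $p_\sigma(W,a)$ increases with $W$, and $\sum_\sigma p_\sigma(W,a)=\dim_{\mathbb Q}W$. For a $K$-subspace $E$ we have $p_\sigma(E,a)=\dim_KE$.

Let $e_\sigma$ be the standard basis vectors of $\mathbb R^d$. Comparing Gram matrices gives
$$D_a(W)-D_{a-xe_\sigma}(W)=\tfrac12\log\det\bigl(1+(e^{2x}-1)\pi_\sigma P\pi_\sigma\bigr).\tag{4.2}$$
In particular $\partial D_a(W)/\partial a_\sigma=p_\sigma(W,a)$. So if $a\le a'$ coordinatewise, then $D_{a'}(W)-D_a(W)$ increases with $W$.

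The function $D_a$ is supermodular [Gr]:
$$D_a(W+W')+D_a(W\cap W')\ge D_a(W)+D_a(W').$$
Hence so is
$$\Phi_a(W)=D_a(W)-\lambda\dim_K(KW).$$
Only finitely many $W$ have $D_a(W)\ge0$, so $\Phi_a$ attains its maximum. By supermodularity, the maximizers are closed under intersection. Let $W_a$ be the smallest maximizer, and put
$$E_a=KW_a,\qquad\rho(a)=\dim_KE_a.$$
Similarly, for a $K$-subspace $E$, let $W_a^E$ be the smallest maximizer of $D_a$ among $\mathbb Q$-subspaces of $E$.

**Lemma 4.1.** *We have $W_a=W_a^{E_a}$. If $a\le a'$, then $W_a\subset W_{a'}$ and $W_a^E\subset W_{a'}^E$.*

*Proof.* If $W\subset E_a$ and $D_a(W)\ge D_a(W_a)$, then $\Phi_a(W)\ge\Phi_a(W_a)$. So both are equalities and $W\supset W_a$. This proves the first claim.

The second is the monotonicity argument of Topkis [To]. We have
$$\Phi_a(W_a)-\Phi_a(W_a\cap W_{a'})\le\Phi_a(W_a+W_{a'})-\Phi_a(W_{a'})\le\Phi_{a'}(W_a+W_{a'})-\Phi_{a'}(W_{a'})\le0 .$$
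Thus $W_a\cap W_{a'}$ maximizes $\Phi_a$, and so equals $W_a$. The proof for $W_a^E$ is the same. ∎

### 4.2. Averaging

For $x\ge0$, put $Z(a,x)=W^{E_a}_{a+x\mathbf 1}$. Define
$$I(a)=\sum_\sigma\int_0^X\bigl(\rho(a)-p_\sigma(W_a,a-xe_\sigma)\bigr)\,dx,\qquad I'(a)=\int_0^X\bigl(d\,\rho(a)-\dim_{\mathbb Q}Z(a,x)\bigr)\,dx.$$
Let $S$ be the slab $g/2+T\le\deg a\le g/2+2T$.

**Lemma 4.2.** *Some $a\in S$ satisfies $I(a)\ge I'(a)-g/8$.*

*Proof.* Multiplication by $u\in U$ is an isometry $L_a\to L_{a+\log|u|}$. It commutes with each $\pi_\sigma$ and preserves $K$-subspaces. So the functions of $a$ considered here are invariant under $\log|U|$. They are bounded, and they are measurable because $V$ has only countably many subspaces.

Let $\operatorname{Av}$ denote the average over $S/\log|U|$, which is compact by Dirichlet's unit theorem. Translating $S$ by $-xe_\sigma$ only shifts the range of $\deg a$ by $x$. So every invariant measurable $F$ with values in $[0,r]$ satisfies
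$$|\operatorname{Av}F(a-xe_\sigma)-\operatorname{Av}F(a)|\le rx/T.\tag{4.3}$$

Fix $\sigma$ and $x$. Put $a'=a-xe_\sigma$ and $F(a)=\rho(a)-p_\sigma(Z(a,x),a)\in[0,r]$. We claim that
$$\rho(a)-p_\sigma(W_a,a')\ \ge\ F(a')-r\bigl(\rho(a)-\rho(a')\bigr).\tag{4.4}$$
By Lemma 4.1, $E_{a'}\subset E_a$. If the inclusion is strict, the right side of (4.4) is at most $0$ and the left side is at least $0$. If $E_{a'}=E_a$, then $a\le a'+x\mathbf 1$ and Lemma 4.1 give $W_a\subset Z(a',x)$, which again gives (4.4).

Average (4.4), and apply (4.3) to $F$ and to $\rho$. This gives
$$\operatorname{Av}\bigl(\rho(a)-p_\sigma(W_a,a-xe_\sigma)\bigr)\ge\operatorname{Av}\bigl(\rho(a)-p_\sigma(Z(a,x),a)\bigr)-2r^2x/T.$$
Summing over $\sigma$ and integrating over $x$, we get $\operatorname{Av}I\ge\operatorname{Av}I'-r^2dX^2/T$. Finally, $r^2dX^2/T=256r^3g/d\le g/8$. ∎

Fix such an $a$, and write $W,E,\rho$ for $W_a,E_a,\rho(a)$. By Proposition 3.2(b) and (4.1),
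$$h(L_a)\ge2T-C_2R>r\lambda.$$
Hence $W\ne0$ and $\rho\ge1$.

Let $A_\sigma$ be the restriction of $\pi_\sigma P\pi_\sigma$ to the $\rho$-dimensional space $E_\sigma=\pi_\sigma(E\otimes\mathbb R)$. Since $W$ contains a $K$-basis of $E$, the eigenvalues of $A_\sigma$ lie in $(0,1]$. By (4.2),
$$\int_0^Xp_\sigma(W,a-xe_\sigma)\,dx=\tfrac12\log\det\bigl(1+(e^{2X}-1)A_\sigma\bigr)\ge\rho X+\tfrac12\log\det A_\sigma .$$
Therefore
$$\sum_\sigma\log\det A_\sigma\le-2I(a).\tag{4.5}$$

### 4.3. Good vectors

Let $v$ be a Gaussian vector of $\Lambda=L_a\cap W$. Let $E'\subsetneq E$ be a $K$-subspace. Since $W$ maximizes $\Phi_a$, every $W'\subset W\cap E'$ satisfies
$$D_a(W')\le D_a(W)-\lambda\le\vartheta(\Lambda)-\lambda.$$
By Lemma 2.1 and (E2), for every $w\in E$,
$$\Pr(v\in w+E')\le\varepsilon:=e^{-\lambda+C_1rd}<\tfrac12 .\tag{4.6}$$

Put $|v|_\sigma^2=\langle A_\sigma^{-1}\pi_\sigma v,\pi_\sigma v\rangle_a$. For $y\in E_\sigma$, (E2) gives
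$$\mathbb E\langle v,y\rangle_a^2\le\|Py\|_a^2/2\pi=\langle A_\sigma y,y\rangle_a/2\pi.$$
Using an eigenbasis of $A_\sigma$, we deduce $\mathbb E|v|_\sigma^2\le\rho/2\pi$.

Call $v\in\Lambda$ *good* if $\sum_\sigma|v|_\sigma^2\le\rho d$. By Markov's inequality, $v$ is good with probability greater than $1/2$. By (4.6), the good vectors span $E$ over $K$. Fix a $K$-basis $v_1,\dots,v_\rho$ of good vectors. Since $A_\sigma\le 1$, they satisfy $\|v_i\|_a^2\le\rho d$.

**Lemma 4.3.** $I'(a)\ge\rho(g-\deg a)$.

*Proof.* Let $M=L\cap E$. Under the pairing $\operatorname{Tr}b$, the dual of $M_{a+X\mathbf 1}$ is
$$M^\vee=\{y\in E:b(y,M)\subset\mathfrak d^{-1}\},\quad\text{with norm }\delta^2\|y\|_{-a}.$$
If $0\ne y\in M^\vee$, then $b(y,v_i)\ne0$ for some $i$, and
$$d/\delta\le\sum_\sigma|\sigma (b(y,v_i))|\le\|y\|_{-a}\sqrt{\rho d}.$$
Since $\delta\ge r$, every nonzero dual vector has length at least $\sqrt{\rho d}$. By (E3), every subgroup of the dual has covolume at least $1$. By duality, every torsion-free quotient of $M_{a+X\mathbf 1}$ has covolume at most $1$. So $E$ itself maximizes $D_{a+X\mathbf 1}$ among its subspaces.

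The function $x\mapsto h(M_{a+x\mathbf 1})$ is convex, with derivative $\dim_{\mathbb Q}Z(a,x)$ almost everywhere. It is nonnegative at $0$, and equals $D_a(E)+\rho dX$ at $X$. Hence $I'(a)\ge-D_a(E)$.

Finally, $[M^\vee:M]\ge[\mathfrak d^{-1}M:M]=\Delta^\rho$, and so $D_a(E)\le\rho(\deg a-g)$. ∎

### 4.4. The contradiction

Let $\beta(v)$ be the determinant of the matrix of $b$-products of $(v,v_2,\dots,v_\rho)$ with $(v_1,\dots,v_\rho)$. This is a nonzero $K$-linear form on $E$, and $\beta(\Lambda)\subset\mathcal O$. Hadamard's inequality for the norm $|\cdot|_\sigma$ gives $|\sigma(\beta(v))|\le e^{c_\sigma}|v|_\sigma$, where
$$e^{c_\sigma}=e^{2\rho a_\sigma}\det A_\sigma\cdot|v_1|_\sigma\prod_{i\ge2}|v_i|_\sigma^2 .$$
By the AM–GM inequality, $\prod_\sigma|v_i|_\sigma^2\le\rho^d$. Combining this with (4.5) and Lemmas 4.2 and 4.3, we get
$$\deg c\le2\rho(2\deg a-g)+\frac g4+rd\log r\le8rT+\frac g4+rd\log r\le g .$$

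By (4.6) applied to $E'=\ker\beta$, the good vectors give at least $1/(2\varepsilon)$ distinct values $\beta(v)$. Each has squared norm at most $rd$ in $\mathcal O_c$. Thus
$$\vartheta(\mathcal O_c)\ge\lambda-O(rd).$$
By (4.1), this contradicts Proposition 3.2(a) when $C$ is large. The first assertion of Theorem A follows.

Now suppose that $K$ has units of all signatures, so that $k=0$. Apply Proposition 3.2(a) with $c=(g/d)\mathbf 1$. The subgroup $\mathbb Z\subset\mathcal O_c$ has covolume $\sqrt{d/\delta}$, so $\log\delta=O(rd)$. Together with the first assertion, this gives $\log\delta=O(r^4\log r)$. ∎

## 5. Proof of Theorem B

If $\log\delta>\frac12d^{1/5}$, Theorem A gives $m_K\gg d^{1/15}$. So it suffices to prove the following.

**Proposition 5.1.** *If $d$ is sufficiently large and $\log\delta\le\frac12d^{1/5}$, then $m_K^{\rm diag}>\exp(d^{1/5})$.*

*Proof.* Put $\ell=d^{1/5}$ and $\eta=\ell^{-2}$. Suppose that $\sum_{i\le r}a_ix_i^2$ is universal, with $r\le e^\ell$.

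For $u$ in $H=\{u\in\mathbb R^d:\deg u=0\}$, put
$$T_u(\alpha)=\sum e^{u_\sigma}\sigma(\alpha),\qquad\mu(u)=\min_{\alpha\in\mathcal O^+}T_u(\alpha).$$
Lemma 2.2(a) gives $2\mu(u)\le2C_0d\delta\le e^\ell$. An element $\alpha\in\mathcal O^+$ with $T_u(\alpha)<2\mu(u)$ is not a sum of two elements of $\mathcal O^+$. So it equals $a_ix^2$ for some $i$ and some $x\in\mathcal O$.

**Step 1: many nearly minimal elements.** Measure volume in $H$ using the first $n=d-1$ coordinates. The compact sets
$$\Omega_\alpha=\{u\in H:T_u(\alpha)=\mu(u)\},\qquad\alpha\in\mathcal O^+,$$
cover $H$. On $\Omega_\alpha$, the numbers $\ell-u_\sigma-\log\sigma(\alpha)$ are nonnegative and have sum at most $d\ell$. So
$$\operatorname{vol}\Omega_\alpha\le(d\ell)^n/n!\le(2e\ell)^n.$$

Let $B=\{u\in H:\|u\|_\infty\le\eta/4\}$. A sum of $n$ independent uniform variables on $[-\eta/4,\eta/4]$ has a symmetric unimodal density. Hence $\operatorname{vol}B\ge(\eta/2)^n/n\ge(\eta/4)^n$. By the Brunn–Minkowski inequality,
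$$\operatorname{vol}(\Omega_\alpha+B)\ge\Bigl(1+\frac\eta{8e\ell}\Bigr)^n\operatorname{vol}\Omega_\alpha\ge e^{\ell^2/50}\operatorname{vol}\Omega_\alpha .$$

Sum this over $\alpha\in\mathcal O^+/U^2$, and compare with the volume of $H/\log U^2$. We find a point $u$ that lies in at least $e^{\ell^2/50}$ of the sets $\Omega_\alpha+B$. Fix this $u$, and write $\mu=\mu(u)$. Each of the corresponding $\alpha$ satisfies $T_u(\alpha)\le e^{\eta/2}\mu\le(1+\eta)\mu$. Hence, for some $a\in\{a_i\}$, the finite set
$$\mathcal X=\{x\in\mathcal O\setminus\{0\}:T_u(ax^2)\le(1+\eta)\mu\}$$
has at least $e^{\ell^2/50-\ell}$ elements.

**Step 2: many square values.** Give $K\otimes\mathbb R$ the inner product $T_u(axy)$. Let $\hat x$ be the unit vector in the direction of $x$. Put $s=\lceil16e\ell\rceil$.

The matrix $(\langle\hat x,\hat y\rangle^s)_{x,y\in\mathcal X}$ has trace $|\mathcal X|$ and rank at most $\binom{d+s-1}s$. Cauchy–Schwarz applied to its eigenvalues gives the Welch bound [We]: for independent uniform $x,y\in\mathcal X$,
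$$\mathbb E\langle\hat x,\hat y\rangle^{2s}\ge\binom{d+s-1}s^{-1}\ge\Bigl(\frac s{2ed}\Bigr)^s\ge(8\eta^2)^s .$$
Since $\mathcal X=-\mathcal X$, it follows that
$$\Pr(\langle\hat x,\hat y\rangle>2\eta)\ge\tfrac12(4\eta^2)^s=e^{-O(\ell\log\ell)}.$$

For such a pair, the totally positive element $a(x^2-xy+y^2)$ has $T_u<2\mu$. (Similar elements are used in [KKOY], which builds on Siegel [Si].) So there is $a'\in\{a_i\}$ for which
$$a(x^2-xy+y^2)=a'z^2\tag{5.1}$$
has a solution $z\in\mathcal O$ with $T_u(a'z^2)<2\mu$, for a proportion $p\ge e^{-O(\ell\log\ell)}$ of all pairs.

Let $m$ be the least integer with $D:=2^m>2d$. Choose $y_1,\dots,y_m\in\mathcal X$ independently and uniformly. By convexity, the expected proportion of $x$ that form such a pair with every $y_j$ is at least $p^m\ge e^{-O(\ell\log^2\ell)}$. The $y_j$ fail to be distinct with probability at most $m^2/|\mathcal X|\le p^m/2$.

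So we can fix distinct $y_1,\dots,y_m$ and a set $\mathcal X'\subset\mathcal X$ with
$$|\mathcal X'|\ge e^{\ell^2/100},\tag{5.2}$$
such that (5.1) has such a solution $z_j(x)$ for every $x\in\mathcal X'$ and $y=y_j$. Fix an embedding $\sigma_1$, and choose signs so that $\sigma_1(z_j(x))>0$.

**Step 3: the determinant method.** For $x\in\mathcal X$, put
$$t(x)=\sigma_1(x)\sqrt{e^{u_{\sigma_1}}\sigma_1(a)}.$$
The $d$ numbers $e^{u_\sigma}\sigma(ax^2)$ are at most $e^\ell$ and have product at least $1$. Hence $e^{-d\ell}\le|t(x)|\le e^{\ell/2}$.

For $J\subset\{1,\dots,m\}$, put
$$z_J=\prod_{j\in J}z_j,\qquad f_J(t)=\prod_{j\in J}\sqrt{t^2-t(y_j)\,t+t(y_j)^2}.$$
Given $x_1,\dots,x_D\in\mathcal X'$, let $\Theta=\det(z_J(x_i))\in\mathcal O$. Let $\Theta_\sigma$ be the determinant obtained by replacing each $z_j$ with $\sigma(z_j)\sqrt{e^{u_\sigma}\sigma(a')}$. Then
$$|N\Theta|\le\prod_\sigma|\Theta_\sigma|,\qquad|\Theta_\sigma|\le(De^{\ell m})^D,\qquad\Theta_{\sigma_1}=\det\bigl(f_J(t(x_i))\bigr).$$

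Put $\kappa=(16De^{\ell m})^{-1}$. Suppose that $t(x_i)=t_0(1+w_i)$ for all $i$, with $0\le w_i\le\kappa$ and $0<|t_0|\le e^{\ell/2}$.

The branch points of $f_J$ have arguments $\pm\pi/3$ or $\pm2\pi/3$. So $f_J(t_0(1+w))$ is holomorphic on $|w|\le1/2$, and it is bounded there by $e^{\ell m}$. Its $q$-th Taylor coefficient is therefore at most $2^qe^{\ell m}$ in absolute value.

Expand $\Theta_{\sigma_1}$ multilinearly in its columns. Only terms with pairwise distinct exponents $q_J$ survive, and these have $\sum q_J\ge D(D-1)/2$. Thus
$$|\Theta_{\sigma_1}|\le(De^{\ell m})^D\sum_{(q_J)\text{ distinct}}(2\kappa)^{\sum q_J}\le(2De^{\ell m})^D(4\kappa)^{D(D-1)/2}.$$
Since $(D-1)/2\ge d$, we get $|N\Theta|\le(8\kappa De^{\ell m})^{dD}<1$. So $\Theta=0$.

It follows that all points $t(x)$, $x\in\mathcal X'$, in one interval $t_0[1,1+\kappa]$ are zeros of a single nontrivial real combination $\sum c_Jf_J$. The $m$ quadratics under the square roots are squarefree and pairwise coprime. So the $f_J$ form a basis of a field of degree $D$ over $\mathbb R(t)$. The norm of $\sum c_Jf_J$ is then a nonzero polynomial of degree at most $mD$. Hence the interval contains at most $mD$ of our points.

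The range of $t(x)$ is covered by $O(d\ell/\kappa)$ such intervals. So $|\mathcal X'|\le e^{O(\ell\log\ell)}$, contradicting (5.2). ∎

## 6. Proof of Theorem C

Fix $d\ge3$ and $r$. Suppose that infinitely many non-isomorphic fields $K_n$ of degree $d$ have universal lattices $L_n$ of rank at most $r$. Embed their rings of integers $\mathcal O_n$ in $\mathbb R^d$ by the real embeddings.

Call a lattice $\Lambda\subset\mathbb R^d$ a *limit* if, along a subsequence,
$$M_n\Lambda=t_n\mathcal O_n,\qquad M_n\to I,$$
where the $M_n$ are real matrices and the $t_n$ are positive diagonal matrices.

Limits exist. The orbit of $\mathcal O_n$ under positive diagonal matrices of determinant $1$ is compact. By McMullen's theorem [Mc], it contains a well-rounded lattice, that is, one whose shortest vectors span $\mathbb R^d$. The well-rounded lattices of covolume $1$ form a compact set.

Fix a limit $\Lambda$. The group $G=\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ acts on $\Lambda\otimes\bar{\mathbb Q}\subset\mathbb C^d$. Choose a linear form $\varphi$ on $\mathbb R^d$ that has positive coefficients and is integral on $\Lambda$. Let $p_\tau$ be the point of the $\tau$-th coordinate axis with $\varphi(p_\tau)=1$.

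**Lemma 6.1.** *Each $p_\tau$ lies in $\Lambda\otimes\bar{\mathbb Q}$. Let $\mathcal P$ be the set of all $G$-conjugates of $p_1,\dots,p_d$. Along a subsequence, every $\sigma$ satisfies*
$$3\,\#\{p\in\mathcal P:(M_np)_\sigma\ne0\}\le r .$$

*Proof.* **The limit form.** The quadratic map $Q_n=M_n^{-1}t_nQ:L_n\to\Lambda$ has image $\{\alpha\in\Lambda:M_n\alpha\in\mathbb R_{\ge0}^d\}$.

Fix a nonprincipal ultrafilter on the indices $n$; "almost all" refers to it. Let $\Gamma$ be the set of sequences $v_n\in L_n$ with $Q_n(v_n)$ bounded, where two sequences are identified if they agree for almost all $n$. It is a group by the Cauchy–Schwarz inequality.

For such a sequence, $Q_n(v_n)$ takes a single value for almost all $n$. This defines a quadratic map
$$Q_\infty:\Gamma\to\Lambda\cap\mathbb R_{\ge0}^d$$
that vanishes only at $0$. Let $B_\infty$ be the symmetric bilinear map with $B_\infty(v,v)=Q_\infty(v)$, and put $\langle v,w\rangle=\varphi(B_\infty(v,w))$. This form is half-integral and positive definite, and any $rd+1$ elements have singular Gram matrix. So $\Gamma$ is free of finite rank.

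Lifting a basis gives, for almost all $n$, a homomorphism $\Gamma\to L_n$ under which $Q_n$ pulls back to $Q_\infty$. Keep only these $n$. Then
$$v\mapsto(M_nQ_\infty(v))_\sigma\ \text{ is positive semidefinite of rank at most $r$ on }\Gamma\otimes\mathbb R.\tag{6.1}$$

Since $M_n\to I$, we have $Q_\infty(\Gamma)\supset\Lambda\cap\mathbb R_{>0}^d$. The map $Q_\infty$ is proper on $\Gamma\otimes\mathbb R$, so its image is a closed cone, and this cone must be $\mathbb R^d_{\ge0}$. By (6.1), $M_n$ maps $\mathbb R^d_{\ge0}$ into itself. Consequently
$$Q_\infty(\Gamma)=\Lambda\cap\mathbb R_{\ge0}^d.\tag{6.2}$$

**Eigenspaces.** For $p\in\mathbb C^d$, let
$$V^p=\{v\in\Gamma\otimes\mathbb C:B_\infty(v,w)=\langle v,w\rangle p\ \text{ for all }w\}.$$
In coordinates given by a basis of $\Lambda$, these are the common eigenspaces of $d$ rational self-adjoint operators. So if $V^p\ne0$, then $p$ has totally real algebraic coordinates in this basis, and $V^p$ is defined over the field $\mathbb Q(p)$ that they generate. Also $p=Q_\infty(v)\in\mathbb R_{\ge0}^d$ for a real unit vector $v\in V^p$. The nonzero spaces $V^p$ are mutually orthogonal and are permuted by $G$.

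Let $\varphi_\tau$ be the sum of the standard coordinates other than the $\tau$-th. Each standard coordinate of $Q_\infty$ is a positive semidefinite form. Hence the kernel of $\varphi_\tau\circ Q_\infty$ is the set of real points of $V^{p_\tau}$. This kernel is nonzero, since $p_\tau\in Q_\infty(\Gamma\otimes\mathbb R)$. So $p_\tau$ is algebraic.

**Their dimensions.** Let $p=p_\tau$ and $F=\mathbb Q(p)\subset\mathbb R$. We show that the $F$-points of $V^p$ represent every $y\in F^+$.

Choose a unit $u$ of $F$ with $|\iota u|<1$ for all embeddings $\iota\ne\mathrm{id}$. After multiplying $y$ by a square, all the points
$$\alpha_j=\sum_\iota\iota(yu^{2j})\,\iota(p),\qquad j\ge0,$$
lie in $\Lambda$. They also lie in $\mathbb R^d_{\ge0}$. By (6.2), $\alpha_j=Q_\infty(v_j)$ for some $v_j\in\Gamma$.

Let $z_j$ be the orthogonal projection of $v_j$ to $V^p$, and put $\gamma_j=yu^{2j}-\langle z_j,z_j\rangle\in F$. As $j\to\infty$,
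$$Q_\infty(v_j-z_j)=\gamma_jp+o(1).$$
The form $\varphi_\tau\circ Q_\infty$ is positive definite on the orthogonal complement of $V^p$. Applying $\varphi_\tau$ therefore gives $v_j-z_j\to0$, and then $\gamma_j\to0$.

For $\iota\ne\mathrm{id}$, the vector $\iota z_j$ is the projection of $v_j-z_j$ to $V^{\iota p}$. So $\iota\gamma_j\to0$ as well. The $\gamma_j$ have bounded denominators, so $\gamma_j=0$ for large $j$. Thus $y$ is represented.

A totally definite space of dimension at most $2$ cannot represent all of $F^+$. Indeed, the nonzero values of $\langle s,t\rangle$ all have valuations of the same parity at a prime that is inert in $F(\sqrt{-st})$. So $\dim V^p\ge3$, and by conjugation this holds for every $p\in\mathcal P$.

For the form in (6.1), the spaces $V^p$ are mutually orthogonal. Its restriction to $V^p$ is $(M_np)_\sigma\langle v,v\rangle$. The lemma follows. ∎

Identify $\Lambda$ with $\mathcal O_n$ by $t_n^{-1}M_n$, so that $\mathcal P\subset K_n\otimes\bar{\mathbb Q}$. Define the *support* of $p$ as the set of embeddings $\sigma$ of $K_n$ with $\sigma(p)\ne0$, that is, with $(M_np)_\sigma\ne0$. Taking supports commutes with $G$. For large $n$, the support of $p_\tau$ contains $\tau$.

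Let $G_0$ be the kernel of the action of $G$ on $\mathcal P$. Discard the finitely many $K_n$ that embed in the fixed field of $G_0$. Then $G_0$ fixes no embedding of $K_n$, and every support is a nonempty union of $G_0$-orbits.

**Fields without intermediate subfields.** Here $G$ acts primitively on the embeddings. Its normal subgroup $G_0$ acts nontrivially, hence transitively. So every support is full, and Lemma 6.1 gives $r\ge3d$. This proves the second assertion of Theorem C.

**The case $r=8$.** Every support has at least two elements. By Lemma 6.1, every $\sigma$ lies in at most two supports. Since $|\mathcal P|\ge d$, double counting shows that $\mathcal P=\{p_1,\dots,p_d\}$, and that the support of $p_\tau$ is a $G_0$-orbit $\{\tau,\tau'\}$. In particular:

$(*)$ *For the rational structure given by any limit lattice, the set of coordinate axes is $G$-stable.*

Pass to a subsequence on which the involution $\tau\mapsto\tau'$ is constant. The nonzero entries of $M_n$ are exactly those in positions $(\tau,\tau)$ and $(\tau',\tau)$.

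The involution $p_\tau\mapsto p_{\tau'}$ pairs points with equal supports. So it commutes with $G$, and maps $G$-orbits in $\mathcal P$ to $G$-orbits. No $p_\tau$ is rational, because a nonzero element of $K_n$ has support of size $d\ge3$.

For each orbit $Gp\subset\mathcal P$, the map $y\mapsto\sum\iota(y)\iota(p)$ identifies $\mathbb Q(p)$ with the rational points in the span of that orbit. So $\Lambda\otimes\mathbb Q$ is a product of fields, whose multiplication operators are diagonal matrices.

In $\mathbb Q(p_1)\ne\mathbb Q$, choose a unit greater than $1$ whose other conjugates have absolute value less than $1$. Extend it by $1$ on the other factors. A suitable power is a positive diagonal matrix $\omega$ with
$$\omega\Lambda=\Lambda,\qquad\omega_1>\omega_{1'},\qquad\prod_{p_\tau\in O}\omega_\tau=1\ \text{ for every orbit }O\subset\mathcal P .$$

For large $n$, let $j_n\ge1$ be least such that $N_n=\omega^{j_n}M_n\omega^{-j_n}$ has an off-diagonal entry of absolute value at least $1$. It exists because the $(1,1')$ entry grows without bound. By minimality the $N_n$ are bounded. So along a subsequence they converge to a matrix $N\ne I$ with diagonal entries $1$.

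The product of the entries in positions $(\tau',\tau)$ and $(\tau,\tau')$ is unchanged by conjugation by $\omega$. So is the product of the entries $(\tau',\tau)$ over an orbit. Since $M_n\to I$, we obtain
$$N_{\tau'\tau}N_{\tau\tau'}=0\ \text{ for all }\tau,\qquad\prod_{p_\tau\in O}N_{\tau'\tau}=0\ \text{ for all }O.\tag{6.3}$$

The first relation gives $\det N=1$. Since $N_n\Lambda=\omega^{j_n}t_n\mathcal O_n$, the lattice $N\Lambda$ is a limit. By $(*)$, the set of lines $N^{-1}\mathbb Rp_\sigma$ is $G$-stable for the rational structure given by $\Lambda$.

The axis $\mathbb Rp_\tau$ belongs to this set exactly when $N_{\tau'\tau}=0$. By (6.3), this holds for at least one $p_\tau$ in each orbit. By $G$-stability, it holds for all $\tau$. Thus $N=I$, a contradiction. ∎
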